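# Derivation of a gluey contact law for heavy rigid bodies of general shape in a 3D Navier–Stokes fluid

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider finitely many smooth rigid bodies in a three-dimensional container filled with an incompressible Navier–Stokes fluid, with no-slip conditions, in the limit where the bodies are much denser than the fluid. For a scalar lubrication equation, Maury showed that this limit is a "gluey" contact law with memory. We derive the corresponding law from the fluid equations. It contains Maury's adhesion potential, together with sliding and rolling frictions proportional to this potential and a lift due to variations of curvature. At any fixed Reynolds number, we prove that weak solutions converge with a rate to the unique solution of the limit system, as long as the contacts are nondegenerate and independent. When the Reynolds number tends to zero, we also obtain convergence of subsequences through redundant contacts, up to jamming.

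## 1. Introduction

### 1.1. Context

A ball of radius $a$ at a small distance $d$ from a wall, in a fluid of viscosity $\mu$, is subject to the lubrication force $-6\pi\mu a^2\dot d/d$. Maury [20] observed that this force leaves a trace when $\mu\to0$. The quantity $\mu\log(1/d)$ converges to an *adhesion potential*, which stores the impulse with which the ball has been pressed against the wall. The ball is released only after the same impulse has been applied in the opposite direction.

This *gluey particle model* and its extension to many particles [18] are used to treat near contacts in simulations of suspensions. Its justification starts from a postulated differential equation for $d$. We ask whether it follows from the equations of the fluid, and what form it takes when the bodies slide, roll, have several contacts or are not spherical.

### 1.2. Model

Let $\Omega\subset\mathbb R^3$ be a smooth bounded domain and set $B_0=\mathbb R^3\setminus\Omega$. For $1\le i\le N$, the body $B_i=c_i+O_i\widehat B_i$ is the closure of a smooth bounded domain, with constant density $\rho_i>0$, center of mass $c_i$ and orientation $O_i\in SO(3)$. We denote by $\mathcal Q$ the compact set of configurations $q=(c_i,O_i)_i$ for which $B_0,\dots,B_N$ have disjoint interiors. The fluid occupies $\mathcal F=\mathbb R^3\setminus\bigcup_iB_i$.

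A vector $W=(\xi_i,\omega_i)_i\in\mathbb R^{6N}$ defines the rigid fields $W_i(X)=\xi_i+\omega_i\times(X-c_i)$, and we set $W_0=0$. The velocity of a curve $q(t)$ is such a vector, denoted by $V(t)$. Given an external acceleration $g\in L^\infty((0,T)\times\mathbb R^3)$, we define
$$
M(q)V\cdot W=\sum_{i\ge1}\rho_i\int_{B_i}V_i\cdot W_i,\qquad F(t,q)\cdot W=\sum_{i\ge1}\rho_i\int_{B_i}g\cdot W_i .
$$
The force $F$ is bounded, and Lipschitz in $q$. With $\Sigma=2\mu D(u)-p\,\mathbb I$ and $\nu_i$ the outer normal of $B_i$, the system reads
$$
\left\{\begin{aligned}
&\rho(\partial_tu+u\cdot\nabla u)=\operatorname{div}\Sigma+\rho g,\quad \operatorname{div}u=0&&\text{in }\mathcal F,\\
&u=V_i&&\text{on }\partial B_i,\ 0\le i\le N,\\
&\tfrac{d}{dt}(MV)\cdot W=F\cdot W+\sum_{i\ge1}\int_{\partial B_i}\Sigma\nu_i\cdot W_i&&\text{for all }W.
\end{aligned}\right.\tag{1.1}
$$
We fix a contact-free initial configuration $q^0$, a velocity $V^0$, and a divergence-free field $u^0\in L^2(\mathbb R^3)$ equal to $V_i^0$ on each $B_i$.

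The solid densities are fixed, so that $1/\mu$ is the Stokes number and $\rho/\mu$ is the Reynolds number. We study the regime
$$
\mu\to0,\qquad 0\le\rho\le \mathrm{Re}_0\,\mu, \tag{1.2}
$$
where $\mathrm{Re}_0$ is arbitrary. After a change of mass unit, this includes bodies of increasing density in a given fluid.

We now describe the limit. For a pair $k=(i,j)$ with $0\le i<j\le N$, let $d_k=\operatorname{dist}(B_i,B_j)$. Suppose that $B_i$ and $B_j$ touch at a single point $X_k$, with unit normal $\nu$ pointing into $B_j$. Let $L_i,L_j$ be their shape operators at $X_k$, counted positively for a convex body, and set
$$
H_k=L_i+L_j,\qquad \kappa_k=\operatorname{tr}H_k,\qquad \nabla\kappa_k=\nabla\operatorname{tr}L_i+\nabla\operatorname{tr}L_j ,
$$
where the gradients are taken along the two surfaces. If the relative field $Z=W_j-W_i$ has angular velocity $\omega$, its normal, sliding and rolling components are
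$$
G_k\cdot W=Z(X_k)\cdot\nu,\qquad \sigma_kW=Z(X_k)-(G_k\cdot W)\nu,\qquad \ell_kW=\nu\times\omega-\tfrac12(L_j-L_i)\sigma_kW .
$$

We call $q\in\mathcal Q$ **regular** if:

- (a) any two of $B_0,\dots,B_N$ have at most one common point;
- (b) $H_k$ is positive definite at each contact;
- (c) there is no jamming, that is, some $W$ satisfies $G_k\cdot W>0$ at all contacts.

We call $q$ **independent** if it is regular and the vectors $G_k$ of its contacts are linearly independent. At each contact we define a vector $n_k=6G_k/\kappa_k$ and a matrix $R_k$ by
$$
W\cdot R_kV=\sigma_kV\cdot\sigma_kW+12\,\ell_kV\cdot H_k^{-1}(H_k+2\kappa_k)^{-1}\Big(\ell_kW-(G_k\cdot W)\frac{\nabla\kappa_k}{\kappa_k}\Big).\tag{1.3}
$$
The limit system has one adhesion potential $\gamma_k$ for each pair:
$$
\frac{d}{dt}(MV)=F+\sum_k\big(\dot\gamma_k\,n_k-\gamma_kR_kV\big),\qquad \gamma_k\ge0,\qquad \gamma_kd_k=0 .\tag{1.4}
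$$
Its solutions, in the sense of Definition 2.2, are called **gluey motions**.

### 1.3. Previous related references

The closest result is Maury's convergence theorem [20] for the equation $\ddot d+\mu\dot d/d=f(t)$. Lefebvre [18] analyzed a numerical scheme for its limit and extended the scheme to many spheres with normal interactions. Macroscopic versions are studied in [19, 22], and vanishing viscosity limits of reduced rebound models in [10]. To our knowledge, a gluey law has not been derived from the fluid–solid Navier–Stokes system, even for one ball. Nor do we know of a derivation from the Stokes equations for several bodies or for non-spherical ones.

The singular part of the stationary Stokes resistance is classical. It was computed by asymptotic methods in [23] for a sphere and in [2, 3] for general surfaces; see [12] for a rigorous justification of the lubrication approximation. These formulas show that tangential resistances are of order $\mu\log(1/d)$, so they already suggest a friction term in (1.4). We claim no novelty for that observation.

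For fixed $\mu$, lubrication multipliers have been used to exclude collisions [11, 13, 14], while grazing collisions can occur in special geometries [15]. Our starting point is the work of Bonheure, Hillairet, Patriarca and Sperone [1] on an ellipse in a 2D channel. They combine a *potential energy of contact* with the momentum of the system. They find that the changing geometry of the gap produces terms as large as the potential itself, and they cancel these terms by a modulation in order to bound the distance uniformly in time.

### 1.4. Main contributions

Weak solutions of (1.1) are defined in Section 2. They need not be unique, and our statements apply to all of them.

**Theorem 1.1.** *There exist $T_*\in(0,T]$ and a gluey motion $(q,\gamma)$ on $[0,T_*)$, passing only through independent configurations, such that either $T_*=T$ or $q(T_*^-)$ is not independent. Any other gluey motion coincides with it on their common interval of definition.*

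*For every $T'<T_*$ and every $\mathrm{Re}_0$, there exist $\mu_0,C>0$ such that any weak solution $(q^\mu,u^\mu)$ with $\mu\le\mu_0$ and $\rho\le\mathrm{Re}_0\,\mu$ is contact-free on $[0,T']$ and satisfies*
$$
\sup_{[0,T']}|q^\mu-q|+\int_0^{T'}|V^\mu-V|\,dt+\sum_k\int_0^{T'}\Big|\mu\log\frac1{d_k(q^\mu)}-\frac{\sqrt{\det H_k}}{2\pi}\gamma_k\Big|\,dt\le C\sqrt\mu .
$$

Here and below, products with $\gamma_k$ are zero where $d_k(q)>0$. The second result allows redundant contacts, which occur for instance in crystalline clusters of equal balls.

**Theorem 1.2.** *Consider a sequence of weak solutions with $\mu\to0$ and $\rho/\mu\to0$. There exist a subsequence, a time $T^*\in(0,T]$ and a gluey motion $(q,\gamma)$ on $[0,T^*)$ such that either $T^*=T$ or $q(T^{*-})$ is not regular, and the following holds. For each $T'<T^*$, the solutions are contact-free on $[0,T']$ for small $\mu$, and on this interval*
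$$
q^\mu\to q\ \text{ uniformly},\qquad V^\mu\to V\ \text{ in }L^2,\qquad \mu\log\frac1{d_k(q^\mu)}\overset{*}{\rightharpoonup}\frac{\sqrt{\det H_k}}{2\pi}\gamma_k\ \text{ in }L^\infty .
$$

**Remark 1.3.** Suppose that the bodies are convex with positive principal curvatures, and that $\Omega$ is a sufficiently large dilate of a given smooth domain. The wall is then almost flat on the scale of any cluster, so (a) and (b) hold. To obtain (c), give the bodies of each cluster the translation velocities $c_i+\xi$, where $\xi$ is a large vector pointing away from the wall. Hence $T^*=T$ for every $N$.

If moreover $N\le2$, a linear relation between the $G_k$ would require the two bodies to span the container along a common normal line. This is impossible, so $T_*=T$ as well.

**Remark 1.4.** Consider a ball of radius $a$ and mass $m$ near a flat part of the wall, with $g$ constant. Let $\xi_\parallel$ be the tangential velocity of its center and set $\varsigma=a\,\omega\times\nu$. Then (1.4) becomes
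$$
m\dot d=m\dot d(0)+mt\,g\cdot\nu+3a\gamma,\qquad m\dot\xi_\parallel=mg_\parallel-\tfrac25\gamma(4\xi_\parallel-\varsigma),\qquad m\dot\varsigma=-\gamma(4\varsigma-\xi_\parallel).
$$
The first equation is Maury's model, up to his sign convention. The other two show that a glued ball is slowed down tangentially. A gluey model with normal forces only is therefore not the limit of (1.1) in general.

The proofs use the potential energy of contact of [1] for a different purpose. Multiplied by $\mu$, it becomes the adhesion potential. The terms caused by the changing geometry are of order one in this scaling, and we compute them instead of cancelling them. In particular, the lift involving $\nabla\kappa_k$ in (1.3) corresponds to the cubic term that enters the modulation in [1]. The gaps are as thin as $e^{-C/\mu}$, so we need remainders that are uniform in the distances. We obtain them by taking $\int dx/h$ as the potential, where $h$ is the thickness of the gap. Grandmont and Hillairet [9] used this functional for an elastic beam.

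At a fixed Reynolds number there is a second difficulty. If part of the energy lost in an impact were passed to the fluid as kinetic energy, the fluid could exert forces of order one. We exclude this by a relative energy estimate. Simultaneous impacts are handled with a norm borrowed from the theory of polyhedral reflection problems [4, 17].

We do not treat unbounded Reynolds numbers, or motion beyond a non-regular configuration. For redundant contacts, we prove neither uniqueness of the limit nor convergence at a fixed positive Reynolds number.

### 1.5. Organization of the paper and notations

Section 2 defines the solutions of both systems. Sections 3 and 4 construct the test fields and compute the contact forces. Theorem 1.2 is proved in Section 5 and Theorem 1.1 in Section 6. A finite-dimensional lemma is postponed to the Appendix.

We write $\|\cdot\|$ for the norm of $L^2(\Omega)$, and we always assume $\mu\le1$ and $\rho\le\mathrm{Re}_0\,\mu$. Constants, including those in $O(\cdot)$, may depend on the data, on $T$, on $\mathrm{Re}_0$ and on a compact set $\mathcal K$ of regular configurations. They never depend on $\mu$, on $\rho$ or on a lower bound for the distances.

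## 2. Weak formulation of the two systems

### 2.1. The fluid–solid system

A field $u\in H_0^1(\Omega)$, extended by zero, is *compatible* with $(q,V)$ if it is divergence-free and equals $V_i$ on each $B_i$. In that case the Poincaré inequality gives $|V|\le C\|\nabla u\|$. Set
$$
\varrho=\rho\mathbf 1_{\mathcal F}+\sum_{i\ge1}\rho_i\mathbf 1_{B_i},\qquad E_f=\frac\rho2\int_{\mathcal F}|u|^2 .
$$

**Definition 2.1.** A weak solution of (1.1) is a pair $(q,u)$ on an interval $[0,T_\mu)$ with the following properties.

1. The curve $q$ is Lipschitz and contact-free, and $q(0)=q^0$. Either $T_\mu=T$, or $T_\mu<T$ and $\min_kd_k\to0$ as $t\to T_\mu$.
2. We have $u\in L^2(0,T_\mu;H_0^1(\Omega))$, and $u(t)$ is compatible with $(q(t),V(t))$ for a.e. $t$.
3. For every Lipschitz divergence-free $\phi$ that is rigid on each body and vanishes on $\partial\Omega$ and near $t=T_\mu$,
$$
\int_0^{T_\mu}\!\!\int_\Omega\big[\varrho u\cdot(\partial_t\phi+u\cdot\nabla\phi)+\varrho g\cdot\phi-\mu\nabla u:\nabla\phi\big]=-\int_\Omega\varrho(0)u^0\cdot\phi(0).\tag{2.1}
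$$
4. For a.e. $t$,
$$
\tfrac12MV\cdot V+E_f+\mu\int_0^t\|\nabla u\|^2\le\tfrac12\int_\Omega\varrho(0)|u^0|^2+\int_0^t\!\!\int_\Omega\varrho g\cdot u .\tag{2.2}
$$

These are the usual finite-energy solutions, stopped at the first contact. For $\rho>0$ they are constructed in [5]; see also [6]. For $\rho=0$, system (1.1) is an ordinary differential equation for $q$ with a smooth resistance matrix. By (2.2) and Grönwall's lemma,
$$
\operatorname*{ess\,sup}_t\big(|V|^2+E_f\big)+\mu\int_0^{T_\mu}\|\nabla u\|^2\le C.\tag{2.3}
$$

### 2.2. Gluey motions

In Section 3.1 we extend $n_k$ and $R_k$ to smooth functions of $q$. Define the matrix $A_k(q)$ by $A_kV=\frac d{dt}n_k(q)+R_kV$ along curves of velocity $V$.

**Definition 2.2.** A gluey motion consists of a Lipschitz curve $q$ of regular configurations with $q(0)=q^0$, and of locally bounded measurable functions $\gamma_k\ge0$, such that for a.e. $t$ we have $\gamma_kd_k=0$ and
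$$
MV-\sum_k\gamma_kn_k=\pi,\qquad\text{where}\quad \pi(t)=M(q^0)V^0+\int_0^t\Big(F-\sum_k\gamma_kA_kV\Big).\tag{2.4}
$$

Two Lipschitz functions that agree on a set have the same derivative a.e. on that set. The definition is therefore independent of the extensions. For the same reason, $\dot d_k=G_k\cdot V$ vanishes a.e. on $\{d_k=0\}$, and so
$$
MV\cdot V=\pi\cdot V\quad\text{a.e.}\tag{2.5}
$$
No impact law has to be added, because (2.4) contains one.

**Proposition 2.3.** *At every time $t$, a gluey motion has a right velocity. It is the projection of $M^{-1}\pi(t)$, in the metric $M$, onto the cone of all $W$ such that $G_k\cdot W\ge0$ at the contacts of $q(t)$.*

*Proof.* Let $W$ be a limit point of $\tau^{-1}\int_t^{t+\tau}V$ as $\tau\to0^+$. Since $d_k\ge0$, the vector $W$ belongs to the cone. Averaging (2.4) gives $MW-\pi(t)=\sum\bar\gamma_kn_k$, where the sum is over the contacts and $\bar\gamma_k\ge0$. By (2.5) and Jensen's inequality, $MW\cdot W\le\pi(t)\cdot W$. Hence each $\bar\gamma_k\,n_k\cdot W$ vanishes. These conditions characterize the projection. ∎

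## 3. Contact forces – Preliminary results

In Sections 3 and 4 we fix a compact set $\mathcal K$ of regular configurations.

### 3.1. Description of the gap

Three smooth bodies with disjoint interiors have no common point. Hence (a), (b), the implicit function theorem and compactness provide $a_0,\delta_0\in(0,\frac12)$ for which the following description holds.

Let $q\in\mathcal K$ and $k=(i,j)$ satisfy $d=d_k(q)\le2\delta_0$. The distance is attained at a unique pair of points. We take orthonormal coordinates $(x,y)\in\mathbb R^2\times\mathbb R$, with origin at the point $X_k\in\partial B_i$ of this pair and with the $y$-axis along the outer normal $\nu$ of $B_i$. In the cylinder $\mathcal C_k=\{|x|<a_0,\ |y|<a_0\}$,
$$
B_i=\{y\le f_-(x)\},\qquad B_j=\{y\ge f_+(x)\},
$$
where $|f_\pm|\le a_0/2$, $f_-(0)=0$, $f_+(0)=d$ and $\nabla f_\pm(0)=0$. The thickness $h=f_+-f_-$ satisfies
$$
C^{-1}(d+|x|^2)\le h\le C(d+|x|^2).
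$$
The cylinder meets no third body and no other such cylinder. Locally in $q$, the axes can be chosen so that they and $f_\pm$ depend smoothly on $q$, including across $d=0$.

The same argument shows that the regular configurations form an open subset of $\mathcal Q$, and so do the independent ones. We extend the definitions of Section 1.2 to $d\le2\delta_0$ by setting $L_j=\nabla^2f_+(0)$, $L_i=-\nabla^2f_-(0)$ and $\nabla\kappa_k=\nabla\Delta h(0)$. In this region $\dot d_k=G_k\cdot V$. Beyond it we take arbitrary smooth extensions.

Integrals in $dx$ are taken over $|x|<a_0$. We often use
$$
\int h^{-1/2}dx\le C,\qquad \int h^{-3/2}dx\le Cd^{-1/2}.\tag{3.1}
$$
For $0<d\le\delta_0$, the gap is $\mathcal G_k=\{|x|<a_0,\ f_-<y<f_+\}$, and in it we set $r=(y-f_-)/h$.

Write $Z=W_j-W_i=(Z_\parallel,Z_y)$ and define
$$
U_W(x)=Z_\parallel(x,f_+(x)),\qquad s_W=Z_y-U_W\cdot\nabla f_++\tfrac12\operatorname{div}(hU_W).
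$$
Since $Z$ is rigid, $Z_y=G_k\cdot W+(\nu\times\omega)\cdot x$ and $\operatorname{div}_xZ_\parallel=0$. In particular $\operatorname{div}U_W=O(|x||W|)$. From
$$
s_W=Z_y-\tfrac12U_W\cdot\nabla(f_++f_-)+\tfrac12h\operatorname{div}U_W
$$
we obtain
$$
U_W=\sigma_kW+O(h^{1/2}|W|),\qquad s_W(0)=G_k\cdot W,\qquad \nabla s_W(0)=\ell_kW+O(d|W|).\tag{3.2}
$$

### 3.2. A trace inequality in the gap

Let $u$ be compatible with $(q,V)$. In $\mathcal G_k$ we set $\tilde u=u-V_i$ and
$$
\Phi_u=\int_{f_-}^{f_+}\tilde u_\parallel\,dy-\frac h2U_V=\frac h2\int_{f_-}^{f_+}(1-2r)\,\partial_y\tilde u_\parallel\,dy .\tag{3.3}
$$
The last inequality in the next lemma is due to Starovoitov [24].

**Lemma 3.1.** *We have $\operatorname{div}\Phi_u=-s_V$, and*
$$
\int\frac{|\Phi_u|^2}{h^3}\,dx\le C\|\nabla u\|^2,\qquad |G_k\cdot V|\le Cd^{1/2}\|\nabla u\| .
$$

*Proof.* The identity follows by integrating $\operatorname{div}\tilde u=0$ across the gap. The first inequality follows from (3.3) and the Cauchy–Schwarz inequality.

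Fix a radial function $\zeta\in C_c^\infty(\{|x|<a_0\})$ with $0\le\zeta\le1$ and $\zeta=1$ near $0$. Put $\varphi=\zeta(x/\sqrt d)$. By (3.2), $\int s_V\varphi=c\,d\,G_k\cdot V+O(d^2|V|)$ with $c=\int\zeta>0$. On the other hand, $|\int s_V\varphi|=|\int\Phi_u\cdot\nabla\varphi|\le Cd^{3/2}\|\nabla u\|$. ∎

### 3.3. Construction of test fields

For contact-free $q$ near $\mathcal K$, we construct a field $w[q,W]$ that is compatible with $(q,W)$, linear in $W$ and locally Lipschitz in $(q,X)$. We work near a fixed $q^*\in\mathcal K$ and then glue with a partition of unity in $q$. All the estimates below are preserved by this gluing.

Let $K^*$ be the set of contacts of $q^*$. Near $q^*$ we have $d_k<\delta_0$ for $k\in K^*$, and the other distances are bounded below.

*The smooth part.* Write $W_i=\operatorname{curl}\psi_i$, with $\psi_i$ polynomial, linear in $W$, and $\psi_0=0$. For $k=(i,j)\in K^*$, fix a cutoff $\theta_k$ independent of $q$, supported in $\mathcal C_k$ and equal to one near the contact point of $q^*$. Set
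$$
\widehat Z^k=\operatorname{curl}\big(\theta_k(\psi_j-\psi_i)\big),\qquad \psi_j'=\psi_j-\sum_{k=(i,j)\in K^*}\theta_k(\psi_j-\psi_i).
$$
Near the contact $(i,j)$ we have $\psi_i'=\psi_j'$. The potentials $\psi_j'$ thus define a single smooth field on a fixed neighborhood of the union of the bodies. We cut it off inside this neighborhood and call its curl $w^0$. This field is smooth in $(q,X)$ with uniform bounds, and $w^0=W_j-\sum_{k=(i,j)\in K^*}\widehat Z^k$ on $B_j$.

*The flux in a gap.* Fix $k\in K^*$ and drop this index. Set
$$
U=\widehat Z_\parallel(x,f_+),\qquad \Phi^0=\int_{-a_0}^{f_+}\widehat Z_\parallel\,dy-\frac h2U .
$$
Both are smooth and compactly supported. Near $x=0$ we have $U=U_W$ and $\operatorname{div}\Phi^0=-s_W$. For an affine function $\alpha=\alpha_0+\beta\cdot x$, consider the flux
$$
\Phi^\alpha=\frac{h^3}{12}\nabla\Big(\frac\alpha{h^2}\Big)=\frac{h\beta-2\alpha\nabla h}{12},\qquad -12\operatorname{div}\Phi^\alpha=2\alpha\Delta h+\beta\cdot\nabla h .
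$$
We choose $\alpha$ so that $\operatorname{div}\Phi^\alpha$ and $-s_W$ agree to first order at $0$. By (3.2), this means
$$
\alpha_0=n\cdot W,\qquad \beta=12(H+2\kappa)^{-1}\Big(\ell W-(G\cdot W)\frac{\nabla\kappa}\kappa\Big)+O(d|W|).\tag{3.4}
$$
The Taylor polynomial of degree two of $\Phi^\alpha-\Phi^0$ is then divergence-free. It equals $\nabla^\perp\varphi$ for a cubic polynomial $\varphi$ with $\varphi(0)=0$. We set $\Phi=\Phi^0+\nabla^\perp(\zeta\varphi)$, so that
$$
\Phi=\Phi^\alpha+O(|x|^3|W|),\qquad |\Phi|\le C\big(h|W|+h^{1/2}|G\cdot W|\big).\tag{3.5}
$$
This correction plays the role of the optimized constant $c_*$ of [1].

*The field in a gap.* We use the usual lubrication profile [1, 7, 8]:
$$
Y=\tfrac12hUr^2+\Phi\,(3r^2-2r^3),\qquad w^k=(\partial_yY,\,-\operatorname{div}_xY)\quad\text{in }\mathcal G_k .
$$
This field is divergence-free. It vanishes for $r=0$ and equals $\widehat Z$ for $r=1$. We extend it by $\widehat Z$ in $B_j$ and by zero elsewhere. Finally,
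$$
w[q,W]=w^0+\sum_{k\in K^*}w^k .
$$

To estimate $w^k$, let $|W|\le1$. We say that a polynomial in $r$ has *order* $p$ if its coefficients $c(x)$ satisfy $|\nabla^lc|\le C_lh^{(p-l)/2}$ for all $l$. Then $U$ has order $0$, $\Phi$ and $\nabla f_\pm$ have order $1$, and $h^{\pm1}$ has order $\pm2$. Since $\nabla_xr=-(\nabla f_-+r\nabla h)/h$, we have the following rules:

- $\nabla_x$ lowers the order by one;
- $\partial_y$ lowers it by two;
- integration in $y$ from either surface raises it by two;
- a function of order $-1$ is bounded in $L^2(\mathcal G_k)$.

The field $Y$ has order $1$, so $w^k_\parallel$ has order $-1$ and $w_y^k$ has order $0$. At fixed $(x,y)$, the derivative $\partial_qr$ has order $-2$, so $\partial_qY$ has order $-1$. The motion of the axes adds at most $C(|w^k|+|\nabla w^k|)$ to $|\partial_qw^k|$.

Let $\mathsf m=h^{-1/2}$ in the gaps and $\mathsf m=1$ in the rest of $\mathcal F$. Using also (3.5), we have shown that in $\mathcal F$
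$$
|w|\le C|W|+C\,\mathsf m\sum_k|G_k\cdot W|\mathbf 1_{\mathcal G_k},\qquad |\nabla w|+|\partial_qw|\le C\,\mathsf m^3|W| .\tag{3.6}
$$
In particular $\|w\|\le C|W|$. The inertia of the fluid will be measured by
$$
\mathcal I=\int_{\mathcal F}\mathsf m^3\big(|u|^2+|V|^2\big).
$$

**Lemma 3.2.** *If $u$ is compatible with $(q,V)$ and $z=u-w[q,V]$, then*
$$
\mathcal I\le C\|\nabla u\|^2\qquad\text{and}\qquad \mathcal I\le C\big(|V|\,\|\nabla u\|+\|z\|^{1/2}\|\nabla z\|^{3/2}\big).
$$

*Proof.* By (3.1), $\int_{\mathcal F}\mathsf m^3\le C$. In a gap we have $|u|\le|\tilde u|+C|V|$ and $\int|\tilde u|^2dy\le h^2\int|\partial_y\tilde u|^2dy$. This gives the first bound.

The same one-dimensional inequality gives $\int_{\mathcal F}\mathsf m^4|z|^2\le C\|\nabla z\|^2$. By Hölder's inequality, $\int_{\mathcal F}\mathsf m^3|z|^2\le C\|z\|^{1/2}\|\nabla z\|^{3/2}$. Finally, (3.6), (3.1) and Lemma 3.1 yield
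$$
\int_{\mathcal F}\mathsf m^3|w[q,V]|^2\le C|V|^2+C\sum_{d_k\le\delta_0}\frac{|G_k\cdot V|^2}{d_k^{1/2}}\le C|V|\,\|\nabla u\| .\qquad∎
$$

## 4. Contact forces – Identifying the adhesion potential

### 4.1. Definition of a potential energy of contact

Let $\chi\ge0$ be smooth, equal to one on $[0,\delta_0]$ and supported in $[0,2\delta_0)$. We define
$$
\mathcal P_k(q)=\chi(d_k)\int\frac{\zeta}{h}\,dx .
$$
Since $\zeta$ is radial, this does not depend on the choice of axes. We write $\dot{\mathcal P}_k$ for its derivative along a curve of velocity $V$.

**Lemma 4.1.** *For $0<d=d_k\le\delta_0$,*
$$
\mathcal P_k=\frac{2\pi}{\sqrt{\det H_k}}\log\frac1d+O(1),\tag{4.1}
$$
$$
\dot{\mathcal P}_k=-\dot d\int\frac\zeta{h^2}\,dx+O(|V|\mathcal P_k),\tag{4.2}
$$
$$
\dot{\mathcal P}_k=-\int\frac{\zeta s_V}{h^2}\,dx+O(|V|).\tag{4.3}
$$

*Proof.* Replacing $h$ by $d+\frac12x\cdot H_kx$ changes $1/h$ by $O(h^{-1/2})$, and (4.1) follows by integration. Since $h-d$ vanishes to second order at $0$ for every $q$, we have $\partial_th=\dot d+O(|V||x|^2)$. This gives (4.2).

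For (4.3), let $Z^-$ and $Z^+$ be the velocities of $B_i$ and $B_j$ relative to the moving axes. They are rigid fields of size $O(|V|)$, and $Z^+-Z^-=V_j-V_i$. We have $\partial_tf_\pm=Z_y^\pm-Z^\pm_\parallel(x,f_\pm)\cdot\nabla f_\pm$. Subtracting these identities gives
$$
\partial_th=s_V-\operatorname{div}(h\bar U),\qquad \bar U=\tfrac12U_V+Z_\parallel^-\big(x,\tfrac12(f_++f_-)\big).
$$
As for $U_V$, rigidity gives $\operatorname{div}\bar U=O(|x||V|)$. Therefore
$$
\dot{\mathcal P}_k+\int\frac{\zeta s_V}{h^2}=\int\frac{\zeta\operatorname{div}(h\bar U)}{h^2}=\int\frac{2\zeta\operatorname{div}\bar U+\bar U\cdot\nabla\zeta}{h}=O(|V|).\qquad∎
$$

### 4.2. The viscous term

The next identity holds for every compatible field, whether or not it solves an equation.

**Proposition 4.2.** *If $q\in\mathcal K$ is contact-free and $u$ is compatible with $(q,V)$, then*
$$
\int_\Omega\nabla u:\nabla w[q,W]=\sum_k\big(\mathcal P_k\,W\cdot R_kV-\dot{\mathcal P}_k\,n_k\cdot W\big)+O(|W|\,\|\nabla u\|).
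$$

*Proof.* Let $|W|\le1$, and write $\simeq$ for equality up to $O(\|\nabla u\|)$. The contribution of $w^0$ and the terms with $k\notin K^*$ are of this size. We fix $k\in K^*$ and write $w=w^k$.

*Step 1: reduction to vertical derivatives.* Since $\nabla V_i$ is constant and $w$ has compact support, we may replace $u$ by $\tilde u$. The integral over $B_j$ is $O(|V|)$. In the gap, incompressibility gives
$$
\nabla\tilde u:\nabla w=\partial_y\tilde u_\parallel\cdot\partial_yw_\parallel+\nabla_x\tilde u_y\cdot\nabla_xw_y+\nabla_x\tilde u_\parallel:\nabla_xw_\parallel+\operatorname{div}_x\tilde u_\parallel\operatorname{div}_xw_\parallel .
$$
The second term is negligible because $\nabla_xw_y$ has order $-1$. The last two are sums of terms $\Xi\,\partial_{x_l}\tilde u_{l'}$ with $\Xi$ of order $-2$. The primitive $\Theta=\int_{f_+}^y\Xi$ has order $0$. It vanishes on the upper and lateral boundaries of the gap, while $\tilde u$ vanishes on the lower one. Two integrations by parts, justified by density, give
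$$
\int_{\mathcal G_k}\partial_y\Theta\,\partial_{x_l}\tilde u_{l'}=\int_{\mathcal G_k}\partial_{x_l}\Theta\,\partial_y\tilde u_{l'}\simeq0 ,
$$
since $\nabla_x\Theta$ has order $-1$. For the first term we use $\partial_yw_\parallel=U/h+6\Phi(1-2r)/h^2$ and (3.3). We obtain
$$
\int_\Omega\nabla u:\nabla w\simeq\int\frac{U_V\cdot U}{h}\,dx+12\int\frac{\Phi_u\cdot\Phi}{h^3}\,dx .\tag{4.4}
$$

*Step 2: evaluation.* By (3.2) and (3.1), the first integral is $\simeq\mathcal P\,\sigma V\cdot\sigma W$. By (3.5),
$$
12\Phi/h^3=\nabla(\zeta\alpha/h^2)+O(h^{-3/2}).
$$
Lemma 3.1 and (4.3) then give
$$
12\int\frac{\Phi_u\cdot\Phi}{h^3}\simeq\int\frac{\zeta\alpha s_V}{h^2}\simeq-\alpha_0\dot{\mathcal P}+\int\frac{\zeta\,(\beta\cdot x)\,s_V}{h^2}.
$$
In the last integral we insert $s_V=G\cdot V+\ell V\cdot x+O(h|V|)$. By (3.1) and Lemma 3.1, the first and third parts contribute at most $C(d^{-1/2}|G\cdot V|+|V|)\le C\|\nabla u\|$. For the second part we use $x=H^{-1}\nabla h+O(|x|^2)$:
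$$
\int\frac{\zeta\,(\beta\cdot x)(\ell V\cdot x)}{h^2}\simeq-\int\zeta\,(\beta\cdot x)\,H^{-1}\ell V\cdot\nabla\frac1h\simeq\mathcal P\,\beta\cdot H^{-1}\ell V .
$$
We conclude with (3.4), the bound $d\,\mathcal P\le C$ and the definition (1.3). ∎

### 4.3. Balance of momentum

**Proposition 4.3.** *Let $(q,u)$ be a weak solution with $q(t)\in\mathcal K$ for $t<t_0\le T_\mu$. Set $\gamma_k=\mu\mathcal P_k(q)$ and define $\pi$ by the integral in (2.4). Then, on $[0,t_0)$,*
$$
\gamma_k\le C,\qquad d_k\ge e^{-C/\mu},\tag{4.5}
$$
$$
\Big|MV-\sum_k\gamma_kn_k-\pi\Big|\le C\Big(\sqrt\mu+\rho\int_0^{t_0}\mathcal I\Big)\le C\Big(\sqrt\mu+\frac\rho\mu\Big)\quad\text{a.e.}\tag{4.6}
$$

*Proof.* Define $P(t)\in\mathbb R^{6N}$ by
$$
P\cdot W=MV\cdot W+\rho\int_{\mathcal F}u\cdot w[q,W].
$$
By (2.3) and (3.6),
$$
|P-MV|\le C\sqrt\rho\le C\sqrt\mu .\tag{4.7}
$$
Fix $W$ and use (2.1) with $\phi=\vartheta(t)\,w[q(t),W]$, where $\vartheta$ is a time cutoff. On $B_i$, the integral of $u\cdot(\partial_tw+u\cdot\nabla w)$ vanishes. Indeed, $\nabla w$ is skew there, while $\partial_tw$ is constant in space and orthogonal to $\dot c_i$.

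It follows that $P$ has an absolutely continuous representative, with $P(0)=M(q^0)V^0+O(\rho)$. By (3.6), for a.e. $t$ and all $W$,
$$
\dot P\cdot W=F\cdot W-\mu\int_\Omega\nabla u:\nabla w[q,W]+O\big(\rho(1+\mathcal I)|W|\big).\tag{4.8}
$$
Proposition 4.2 turns this into
$$
\dot P=F+\sum_k(\dot\gamma_kn_k-\gamma_kR_kV)+O\big(\mu\|\nabla u\|+\rho+\rho\mathcal I\big).\tag{4.9}
$$
We integrate in time, using (4.7), $\gamma_k(0)=O(\mu)$ and $\mu\int\|\nabla u\|\le C\sqrt\mu$. This gives the first inequality in (4.6). The second follows from Lemma 3.2 and (2.3).

By (c), each $q^*\in\mathcal K$ admits a vector $W$ such that $n_k\cdot W\ge1$ near $q^*$ for all $k\in K^*$. The other $\gamma_k$ are $O(\mu)$ there. By compactness,
$$
\sum_k\gamma_k\le C\Big|\sum_k\gamma_kn_k\Big|+C\mu .
$$
With (4.6) and (2.3), this yields $\sum\gamma_k(t)\le C+C\int_0^t\sum\gamma_k$. Grönwall's lemma and (4.1) give (4.5). ∎

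## 5. Convergence at vanishing Reynolds number

*Proof of Theorem 1.2.* Extend $q^\mu$ by a constant after $T_\mu$. By (2.3), a subsequence converges uniformly on $[0,T]$ to a Lipschitz curve $q$, and $V^\mu\overset*\rightharpoonup V$. Let $T^*$ be the first time at which $q$ is not regular, or $T$ if there is none. Then $T^*>0$.

Fix $T'<T^*$, and let $\mathcal K$ be a compact neighborhood of $q([0,T'])$ in $\mathcal Q$ made of regular configurations. For small $\mu$ it contains $q^\mu([0,T'])$, and (4.5) implies $T_\mu>T'$.

The functions $\gamma_k^\mu$ of Proposition 4.3 are bounded, and the $\pi^\mu$ are uniformly Lipschitz. After a further extraction, $\gamma_k^\mu\overset*\rightharpoonup\gamma_k\ge0$ and $\pi^\mu\to\pi$ uniformly. Since $\gamma_k^\mu d_k(q^\mu)\le C\mu$, we have $\gamma_kd_k=0$. Passing to the limit in (4.6) gives $MV-\sum\gamma_kn_k=\pi$, and hence also (2.5).

To identify $\pi$ we need the strong convergence of $V^\mu$. By Lemma 3.1 and (4.1),
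$$
|\gamma_k^\mu\,n_k\cdot V^\mu|\le C\mu\|\nabla u^\mu\|\longrightarrow0\quad\text{in }L^2(0,T').
$$
Taking the scalar product of the vector in (4.6) with $V^\mu$, we find
$$
\lim\int_0^{T'}M(q^\mu)V^\mu\cdot V^\mu=\int_0^{T'}\pi\cdot V=\int_0^{T'}M(q)V\cdot V .
$$
Thus $V^\mu\to V$ in $L^2$. The products $\gamma_k^\mu A_k(q^\mu)V^\mu$ then converge weakly to $\gamma_kA_k(q)V$, which proves (2.4). The convergence of $\mu\log(1/d_k)$ follows from (4.1). A diagonal extraction as $T'\uparrow T^*$ completes the proof. ∎

## 6. Convergence at fixed Reynolds number

In this section $\mathcal K$ consists of independent configurations. Both steps of the argument rely on the following lemma, which is proved in the Appendix.

**Lemma 6.1.** *Every symmetric positive definite matrix $S_*$ has a neighborhood $\mathcal N$ among such matrices, and a constant $C$, with the following properties. Let $S:[t_1,t_2]\to\mathcal N$ be Lipschitz, let $\mathsf y$ be absolutely continuous, and suppose that $\dot{\mathsf y}=S\lambda+b$ with $\lambda$ and $b$ integrable.*

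*(i) If $\lambda_k\mathsf y_k\le0$ a.e. for all $k$, then*
$$
\int_{t_1}^{t_2}|\lambda|\le C\Big(|\mathsf y(t_1)|+\int_{t_1}^{t_2}|b|\Big).
$$

*(ii) If $\lambda_k(\mathsf y_k-v_k)\le0$ a.e. for all $k$, where the $v_k$ are measurable and $|v_k|\le\varepsilon$ with $0<\varepsilon\le1$, then*
$$
\int_{t_1}^{t_2}\sum_k\lambda_kv_k\ge-C\varepsilon\Big(|\mathsf y(t_1)|+\int_{t_1}^{t_2}\big(|b|+|\dot S|\big)\Big).
$$

For $q^*\in\mathcal K$, the matrix $S(q)=(G_k\cdot M^{-1}G_l)_{k,l\in K^*}$ is positive definite at $q^*$. We cover $\mathcal K$ by finitely many open sets $\mathcal U$, each attached to some $q^*$. On $\mathcal U$ we require that $S(q)\in\mathcal N$, that $d_k<\delta_0$ for $k\in K^*$, and that the other distances are bounded below.

### 6.1. The kinetic energy of the fluid

**Proposition 6.2.** *In the setting of Proposition 4.3, and for small $\mu$,*
$$
\operatorname*{ess\,sup}_{t<t_0}E_f+\rho\int_0^{t_0}\mathcal I\le C\sqrt\mu .
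$$

*Proof.* Set $v=M^{-1}P-V$. By (4.7), $|v|\le C\sqrt\mu$.

*Step 1.* We claim that, for $t<t_0$,
$$
\int_0^tv\cdot\dot P\ge-C\sqrt\mu .\tag{6.1}
$$
Since $V$ is bounded, $[0,t]$ splits into a bounded number of intervals on each of which $q$ stays in one set $\mathcal U$. On such an interval, (4.9), (4.2) and (4.5) give
$$
\dot P=\sum_{k\in K^*}\lambda_kG_k+b_0,\qquad \lambda_k=-\frac{6\mu}{\kappa_k}\,\dot d_k\int\frac\zeta{h^2}\,dx,\qquad \int|b_0|\le C .
$$
The bounded vector $\mathsf y=(G_k\cdot M^{-1}P)_{k\in K^*}$ thus satisfies $\dot{\mathsf y}=S(q)\lambda+b$ with $\int|b|\le C$. With $v_k=G_k\cdot v$, we have $\lambda_k(\mathsf y_k-v_k)=\lambda_k\dot d_k\le0$. Lemma 6.1(ii) proves (6.1).

*Step 2.* An inertia tensor $J_i$ satisfies $\dot J_i\omega_i\cdot\omega_i=0$, so that $\dot MV\cdot V=0$. Hence
$$
\frac d{dt}\Big(\tfrac12M^{-1}P\cdot P\Big)=V\cdot\dot P+v\cdot\dot P+O(\sqrt\mu).
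$$
We integrate this identity using (6.1) and (4.7), and we evaluate $V\cdot\dot P$ by (4.8) with $W=V(t)$. For a.e. $t$,
$$
\tfrac12MV\cdot V\ge\tfrac12M(q^0)V^0\cdot V^0+\int_0^t\Big(F\cdot V-\mu\int_\Omega\nabla u:\nabla w[q,V]-C\rho\mathcal I\Big)-C\sqrt\mu .
$$
We subtract this from (2.2). With $z=u-w[q,V]$, we get
$$
E_f(t)+\mu\int_0^t\!\!\int_\Omega\nabla u:\nabla z\le C\sqrt\mu+C\rho\int_0^t\mathcal I .
$$
The field $z$ is compatible with $(q,0)$. Proposition 4.2 applied to $z$ gives $|\int\nabla z:\nabla w[q,V]|\le C\|\nabla z\|$. Consequently $\int\nabla u:\nabla z\ge\frac12\|\nabla z\|^2-C$.

Next, $\rho\|z\|^2\le4E_f+C\rho$. The second bound of Lemma 3.2, Young's inequality and (1.2) then yield
$$
C\rho\mathcal I\le\frac\mu4\|\nabla z\|^2+C'\big(E_f+\mu+\mu\|\nabla u\|\big).\tag{6.2}
$$
It follows that
$$
E_f(t)+\frac\mu4\int_0^t\|\nabla z\|^2\le C\sqrt\mu+C\int_0^tE_f .
$$
Grönwall's lemma bounds the left-hand side by $C\sqrt\mu$. A second use of (6.2) bounds $\rho\int\mathcal I$. ∎

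### 6.2. Stability estimate

Let $\tilde q$ be a Lipschitz curve in $\mathcal K$ on $[0,t_0)$, with $\tilde q(0)=q^0$. Let $\tilde\gamma_k\ge0$ be bounded functions, and define $\tilde\pi$ by the integral in (2.4). We call $(\tilde q,\tilde\gamma)$ an *$\varepsilon$-motion* if, for some $\delta\in[0,\varepsilon]$ and all $k$,
$$
\Big|M\tilde V-\sum_l\tilde\gamma_ln_l-\tilde\pi\Big|\le\varepsilon\ \text{ a.e.},\qquad \int_0^{t_0}\Big(\tilde\gamma_k\mathbf 1_{\{\tilde d_k>\delta\}}+\big|\dot{\tilde d}_k\big|\mathbf 1_{\{\tilde d_k\le\delta\}}\Big)\le\varepsilon .\tag{6.3}
$$
A gluey motion in $\mathcal K$ is a $0$-motion.

**Proposition 6.3.** *Let $(q,\gamma)$ be a gluey motion with $q([0,T'])\subset\mathcal K$, and let $\Lambda>0$. There exist $\varepsilon_0,C>0$ such that every $\varepsilon$-motion with $\varepsilon\le\varepsilon_0$, $t_0\le T'$ and $|\tilde V|+|\tilde\gamma|\le\Lambda$ satisfies*
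$$
\sup_{[0,t_0)}|q-\tilde q|+\int_0^{t_0}\big(|V-\tilde V|+|\gamma-\tilde\gamma|\big)\le C\varepsilon .
$$

*Proof.* Set $D=|q-\tilde q|+|\pi-\tilde\pi|$. All coefficients are Lipschitz in $q$, so (2.4) and (6.3) give
$$
|V-\tilde V|+|\dot D|\le C\big(D+|\gamma-\tilde\gamma|+\varepsilon\big).\tag{6.4}
$$
Split $[0,T']$ into finitely many closed intervals on each of which $q$ stays in one set $\mathcal U$. We argue by induction on these intervals. Assume that $D(t_1)\le C\varepsilon$ at the left end of one of them, and consider times $t$ up to which $\tilde q$ also stays in $\mathcal U$. For $k\in K^*$, set
$$
\mathsf y_k=d_k-(\tilde d_k-\delta)_+,\qquad \lambda_k=\frac6{\kappa_k(q)}\Big(\gamma_k-\tilde\gamma_k\mathbf 1_{\{\tilde d_k\le\delta\}}\Big).
$$
Since $\gamma_kd_k=0$, we have $\lambda_k\mathsf y_k\le0$. For $k\notin K^*$ we have $\gamma_k=0$ and $\tilde d_k>\delta$.

We substitute (2.4) and (6.3) in $\dot d_k=G_k\cdot V$ and in the same identity for $\tilde d_k$. This gives
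$$
\dot{\mathsf y}=S(q)\lambda+b,\qquad \int_{t_1}^t|b|\le C\varepsilon+C\int_{t_1}^tD,\qquad |\mathsf y(t_1)|\le C\varepsilon .
$$
Lemma 6.1(i) and (6.3) imply
$$
\int_{t_1}^t|\gamma-\tilde\gamma|\le C\varepsilon+C\int_{t_1}^tD .
$$
By (6.4) and Grönwall's lemma, $D(t)\le C\varepsilon$. For small $\varepsilon$, the curve $\tilde q$ therefore cannot leave $\mathcal U$ during the interval. The integral bounds follow from the last display and (6.4). ∎

### 6.3. Proof of Theorem 1.1

Theorem 1.2 with $\rho=0$ provides a gluey motion. Let $T_*$ be the first time at which it is not independent, or $T$ if there is none. Fix $T'<T_*$ and a compact neighborhood $\mathcal K$ of $q([0,T'])$ in $\mathcal Q$ made of independent configurations. By Proposition 6.3 with $\varepsilon=0$, any other gluey motion agrees with $(q,\gamma)$ as long as it stays in $\mathcal K$, and therefore it cannot leave $\mathcal K$ before $T'$. This proves uniqueness.

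Now let $(q^\mu,u^\mu)$ be a weak solution. Let $t_0\le\min(T',T_\mu)$ be maximal such that $q^\mu\in\mathcal K$ on $[0,t_0)$. By (4.6) and Proposition 6.2, the first condition in (6.3) holds with $\varepsilon=C\sqrt\mu$. For the second, take $\delta=\mu^2$. By (4.1), Lemma 3.1 and (2.3),
$$
\gamma_k^\mu\mathbf 1_{\{d_k>\delta\}}\le C\mu(1+|\log\mu|),\qquad \int_0^{t_0}|\dot d_k|\mathbf 1_{\{d_k\le\delta\}}\le C\mu\int_0^{t_0}\|\nabla u^\mu\|\le C\sqrt\mu .
$$
Thus $(q^\mu,\gamma^\mu)$ is a $C\sqrt\mu$-motion, with $V^\mu$ and $\gamma^\mu$ uniformly bounded, and Proposition 6.3 applies.

For small $\mu$, the curve $q^\mu$ stays away from the relative boundary of $\mathcal K$. By (4.5), it reaches no contact. Hence $t_0=T'<T_\mu$. The estimate of the theorem follows from Proposition 6.3 and (4.1). ∎

## Appendix A. Proof of Lemma 6.1

### A.1. A norm adapted to successive projections

The norm below is the one used for polyhedral reflection problems in [17]; see also [4], where an estimate of type (i) is proved for constant $S$, and [21] for products of projections. We include the construction for completeness.

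Equip $\mathbb R^m$ with the norm $|p|_*^2=p\cdot S_*^{-1}p$. The orthogonal projection onto $\{p_k=0\}$ is
$$
\Pi_kp=p-p_kS_*e_k/(S_*)_{kk}.
$$
A *path* from $p$ is a finite sequence $p^0=p$, $p^l=\Pi_{k_l}p^{l-1}$. Let $\Psi(p)$ be the supremum of the lengths $\sum_l|p^l-p^{l-1}|_*$ of such paths.

We first show that $\Psi$ is finite. For a set of indices $J$, let $E_J=\operatorname{span}\{S_*e_k:k\in J\}$. For $k\in J$, the map $\Pi_k$ preserves $E_J$ and fixes $E_J^\perp$. We prove two assertions by induction on $|J|$:

1. A product of projections whose set of indices is exactly $J$ has norm at most $\tau_J<1$ on $E_J$.
2. A path from $p$ with indices in $J$ has length at most $C_J|p|_*$.

Both are trivial for $J=\emptyset$. A product as in the first assertion begins by applying $\Pi_k\Pi'$, where $\Pi'$ uses exactly the indices of $J'=J\setminus\{k\}$. Write $p\in E_J$ as $p'+p''$, with $p'\in E_{J'}$ and $p''\perp E_{J'}$. Then $|p_k''|\ge c|p''|_*$, and
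$$
|p|_*^2-|\Pi_k\Pi'p|_*^2\ge(1-\tau_{J'}^2)|p'|_*^2+\frac{|(\Pi'p')_k+p_k''|^2}{(S_*)_{kk}}\ge c'|p|_*^2 .
$$
This proves the first assertion.

For the second, we may assume $p\in E_J$. Cut the path into successive shortest blocks that use all the indices of $J$, followed by an incomplete block. Except for its last step, each block uses fewer indices. By induction, its length is at most a constant times the norm of its starting point. These norms decay geometrically by the first assertion, and the second follows.

Thus $\Psi$ is a finite-valued supremum of seminorms, and it satisfies
$$
\Psi(p)\ge|p-\Pi_kp|_*+\Psi(\Pi_kp).
$$
In particular it is a norm. By convexity, every subgradient $\eta\in\partial\Psi(p)$ satisfies $\eta\cdot(p-\Pi_kp)\ge|p-\Pi_kp|_*$. For $p_k\ne0$, this reads $\operatorname{sgn}(p_k)(S_*\eta)_k\ge(S_*)_{kk}^{1/2}$.

Subgradients of a norm are bounded. After multiplying $\Psi$ by a constant, we can therefore choose a compact neighborhood $\mathcal N$ of $S_*$ such that
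$$
\operatorname{sgn}(p_k)\,(S\eta)_k\ge1\qquad\text{whenever }S\in\mathcal N,\ \eta\in\partial\Psi(p),\ p_k\ne0 .\tag{A.1}
$$

### A.2. Proof of (i)

Let $J=\{k:\mathsf y_k(t)=0\}$. For a.e. $t$ we have $\dot{\mathsf y}_k=0$ for $k\in J$, and $\frac d{dt}\Psi(\mathsf y)=\eta\cdot\dot{\mathsf y}$ for every $\eta\in\partial\Psi(\mathsf y)$.

At such a time, minimize $\Psi$ on $\mathsf y+\operatorname{span}\{Se_k:k\in J\}$. At a minimizer $p$ there is $\eta\in\partial\Psi(p)$ with $(S\eta)_k=0$ for $k\in J$. By (A.1), $p_k=0$ for $k\in J$. Since $(S_{kl})_{k,l\in J}$ is invertible, $p=\mathsf y$. With this $\eta$, (A.1) and the sign condition give
$$
\frac d{dt}\Psi(\mathsf y)=\lambda\cdot S\eta+b\cdot\eta\le-\sum_{k\notin J}|\lambda_k|+C|b| .
$$
The equations $\dot{\mathsf y}_k=0$ for $k\in J$ also give $\sum_{k\in J}|\lambda_k|\le C(|b|+\sum_{k\notin J}|\lambda_k|)$. Integration in time proves (i).

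### A.3. Proof of (ii)

Consider the Moreau envelope
$$
\Psi_\varepsilon(S,\mathsf y)=\min_p\Big\{\varepsilon\Psi(p)+\tfrac12(\mathsf y-p)\cdot S^{-1}(\mathsf y-p)\Big\}.
$$
We have $0\le\Psi_\varepsilon\le\varepsilon\Psi(\mathsf y)$. The minimizer $p$ is unique, so $\Psi_\varepsilon$ is of class $C^1$; see for instance [16]. Moreover $\mathsf y-p=\varepsilon S\eta$ for some $\eta\in\partial\Psi(p)$. Hence
$$
\frac d{dt}\Psi_\varepsilon=\varepsilon\,\eta\cdot\dot{\mathsf y}-\tfrac{\varepsilon^2}2\,\eta\cdot\dot S\eta\le\lambda\cdot(\mathsf y-p)+C\varepsilon\big(|b|+|\dot S|\big).
$$
It remains to check that $\lambda_k(\mathsf y_k-p_k)\le\lambda_kv_k$ for each $k$. If $p_k=0$, this is the hypothesis. If $p_k>0$, then (A.1) gives $\mathsf y_k-p_k\ge\varepsilon\ge v_k$. In particular $\mathsf y_k>v_k$, so $\lambda_k\le0$ and the inequality follows. The case $p_k<0$ is symmetric. Integration in time proves (ii). ∎
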